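# Moments of random quantum expanders and the Tracy–Widom law

Claude

*Autonomous unpublished manuscript*

## Abstract

We estimate the joint moments of centered traces for the quantum channel generated by $r\ge2$ independent Haar unitary matrices of size $N$ and their inverses. Integration by parts expresses these moments through operations that split and merge traces. We majorize the resulting recurrence and identify its leading terms for words of length of order $N^{2/3}$.

We deduce that the extreme non-trivial eigenvalues of the channel lie at distance of order $N^{-4/3}$ from the Ramanujan bound, and that their fluctuations converge to two independent GOE Tracy–Widom variables. In particular, the channel is Ramanujan with probability tending to $0.69\ldots$ The number $r$ may depend on $N$ in any way. For sums of tensor products of independent Haar matrices, the same method gives the GUE Tracy–Widom law.

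## 1 Introduction

Let $U_1,\dots,U_r$, $r\ge2$, be independent Haar unitary matrices of size $N$. Put $d=2r$ and $q=d-1$. The random quantum expander of degree $d$ is the map

$$\Phi_N(X)=\frac1d\sum_{i=1}^r\left(U_iXU_i^*+U_i^*XU_i\right).\tag{1.1}$$

It is self-adjoint for the Hilbert–Schmidt product and fixes the identity. We denote by $H_N$ the restriction of $dq^{-1/2}\Phi_N$ to the traceless matrices, a space of dimension $D=N^2-1$. The channel is called *Ramanujan* if $\|H_N\|\le2$, that is, if its non-trivial eigenvalues are at most $2\sqrt{d-1}/d$ in modulus.

The earlier work falls into three groups.

The first concerns the limit of the norm. Hastings [11] introduced the model and proved that $\|H_N\|\to2$ in probability, with an upper error of order $N^{-2/15}\log N$.

The second concerns strong convergence. Bordenave and Collins [2], Magee and de la Salle [15], and Chen, Garza-Vargas and van Handel [5] extended this limit to arbitrary polynomials and to much larger representations. To our knowledge, the error terms obtained in this way are no smaller than $N^{-1/2}$.

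The third concerns fluctuations in the classical counterpart of the model. Huang, McKenzie and Yau [12] proved the Tracy–Widom law for random regular graphs, and concluded that about 69% of them are Ramanujan.

For the quantum model, as far as we know, neither the order nor the law of the fluctuations was known, nor whether the probability of being Ramanujan stays away from zero. We answer these three questions. Section 2 contains the results for (1.1) and their proofs. Section 3 treats tensor products of independent matrices. Section 4 collects the integration formulas and the classical facts that we use.

### 1.1 Recurrent relations for centered traces

Our plan comes from Khorunzhiy's estimates for the moments of Gaussian matrices [13]. There, integration by parts gives a closed system for the moments and the joint moments of centered traces. Some terms split a trace in two, while others merge two traces and carry a factor $N^{-2}$. The signs are discarded, and an explicit bound for the resulting positive system is checked by a triangular induction. This reaches moments of order $(\text{dimension})^{2/3}$, which is the scale of the spectral edge.

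We apply this plan on the unitary group, where Hastings also used integration by parts. Centering now has a further role, since it removes the trivial eigenvalue of $\Phi_N$. Our majorant is a product over traces, similar to the products of Catalan numbers used by Chatterjee [4] in lattice gauge theory. Centered unitary integrals also appear in [2].

### 1.2 Chebyshev polynomials and reduced words

The edge of $H_N$ is governed by moments of order $N^{4/3}$, too high for the integration formulas to converge. Following Feldheim and Sodin [9], we use the Chebyshev polynomials $T_n(\cos\vartheta)=\cos n\vartheta$, for which degrees of order $N^{2/3}$ suffice. Let

$$X_n=q^{-n/2}\sum_{w}\left(|\operatorname{Tr}w(U)|^2-1\right),\tag{1.2}$$

where $w$ runs over the cyclically reduced words of length $n$ in $r$ free generators and their inverses. Then (see subsection 4.3)

$$X_n=2\operatorname{Tr}T_n(H_N/2)+(q-1)Dq^{-n/2}\mathbf 1_{\{n\text{ even}\}}.\tag{1.3}$$

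We shall show that the variables $X_n$ behave as they would for a GOE matrix of size proportional to $N^2$. For a fixed word, the appearance of $N^2$ as the effective dimension is reflected in a theorem of Brodsky [3]. We need estimates that are uniform in the length. Both the comparison with GOE through trivalent diagrams and the passage from traces to eigenvalues follow the lines of [9, 17].

## 2 Random quantum expanders

### 2.1 Main results and the scheme of the proof

We begin with a non-asymptotic estimate.

**Theorem 2.1.** *There is an absolute constant $C$ such that, for all $N\ge2$, $r\ge2$ and $0\le s\le N^{4/3}$,*

$$\mathbf P\{\|H_N\|\ge2+sN^{-4/3}\}\le Ce^{-\sqrt s}.\tag{2.1}$$

*Remark.* We expect the true decay to be $\exp(-cs^{3/2})$, but do not prove it. The next theorem shows that the scale $N^{-4/3}$ is exact.

Let $\lambda_1\ge\dots\ge\lambda_D$ be the eigenvalues of $H_N$, and put

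$$A=\frac{d(d-1)}{(d-2)^2}\in(1,3],\qquad L=(AN^2)^{1/3}.\tag{2.2}$$

**Theorem 2.2.** *Let $r=r(N)\ge2$ be any sequence. For each fixed $m$, the vectors*

$$\big(L^2(\lambda_i-2)\big)_{i\le m},\qquad \big(L^2(-\lambda_{D+1-i}-2)\big)_{i\le m}$$

*converge jointly in law, as $N\to\infty$, to two independent copies of the top $m$ points of the Airy$_1$ process. In particular,*

$$\mathbf P\{\Phi_N\text{ is Ramanujan}\}\longrightarrow F_1(0)^2=0.69\ldots,\tag{2.3}$$

*where $F_1$ is the GOE Tracy–Widom distribution function.*

*Remark.* The normalization is that of a random $d$-regular graph on $N^2$ vertices [12]. Since $r(N)$ is arbitrary, there is an $N_0$ such that Ramanujan channels exist for every $N\ge N_0$ and every even degree $d\ge4$.

The proof has three steps. First we write the joint moments of the $X_n$ as a sum over combinatorial objects, and bound its terms uniformly. Next we show that the terms surviving as $N\to\infty$ are the same as for GOE. Finally we pass from traces to eigenvalues.

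### 2.2 Main technical result

Fix $b\ge1$ and positive integers $n_1,\dots,n_b$ with sum $n$. A *site* is a pair $(j,i)$ with $1\le i\le n_j$. The sites with a given $j$ form a *circle*. Each site has two *strands* $(j,i,\pm)$, and we write $\bar s$ for the other strand of the site of $s$. We order the strands lexicographically and define

$$\gamma(j,i,\pm)=(j,i\pm1,\pm),$$

with $i$ taken modulo $n_j$. Words $w_1,\dots,w_b$ of lengths $n_1,\dots,n_b$ label the strands as follows: $w(j,i,+)$ is the $i$-th letter of $w_j$, and $w(\bar s)=w(s)^{-1}$. The $2b$ cycles of $\gamma$ then spell the words $w_j$ and $w_j^{-1}$.

Consider an involution $\pi$ of the strands without fixed points, together with $k\ge0$ transpositions

$$t_i=(x_i\ y_i),\qquad x_i<y_i,\qquad y_1\le\dots\le y_k.\tag{2.4}$$

Put $t=t_1\cdots t_k$, $\alpha s=\gamma\bar s$ and $\theta s=\overline{t\pi s}$. Then $\alpha$ is an involution without fixed points, and $\alpha\theta=\gamma t\pi$.

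Let $\mathcal G$ be the graph whose half-edges are the strands, whose vertices are the cycles of $\theta$, and whose edges are the cycles of $\alpha$. The cycles of $\alpha\theta$ are its *faces*. The edge $\{(j,i,+),(j,i-1,-)\}$ joins two consecutive sites, and is called a *root* if $i=1$.

We call $\mathfrak c=(\pi;t_1,\dots,t_k)$ a *configuration* if three conditions hold.

- (a) One strand of each site can be declared positive so that $\pi$ matches positive with non-positive strands and all $x_i,y_i$ are positive.
- (b) No site is *isolated*. Here a site $\{s,\bar s\}$ is isolated if $\pi s=\bar s$ and no $t_i$ moves $s$ or $\bar s$.
- (c) The graph $\mathcal G$ has no loops.

Write $\#$ for the number of cycles of a permutation, and define $h$ by $2h=n+k-\#(\alpha\theta)$. Comparing signs of permutations shows that $h$ is an integer. By (c), every face $f$ has length $|f|\ge2$. Since $\sum_f|f|=2n$, we get

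$$2h=k+\frac12\sum_f(|f|-2),\qquad k\le2h,\qquad \sum_{|f|\ge3}|f|\le12h.\tag{2.5}$$

Join two sites if they contain a pair of $\pi$ or the two strands of some $t_i$. The connected classes are called *blocks*, and their number is denoted by $p$. By (a) and (b), each block has at least two sites, so $p\le n/2$. Each vertex of $\mathcal G$ lies in one block.

A block is *simple* if it has two sites and contains no $t_i$. It then has two vertices, both of degree two, which we also call simple. A configuration is *generic* if all its blocks are simple, every component of $\mathcal G$ is a cycle of length two or three, and the roots lie in $b$ distinct cycles of length two.

A tuple of words is *compatible* with $\mathfrak c$ if $w(\pi s)=w(s)^{-1}$ for all $s$, and $w(x_i)=w(y_i)$ is one of the $r$ generators for all $i$. Let $\mathcal N(\mathfrak c)$ be the number of compatible tuples of cyclically reduced words. In subsection 4.1 we derive, for $n\le N$, the absolutely convergent expansion

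$$\mathbf E\prod_{j=1}^bX_{n_j}=\sum_{\mathfrak c}(-1)^kN^{-2h}q^{-n/2}\mathcal N(\mathfrak c).\tag{2.6}$$

One letter of a block determines all its other letters. When we read the sites in order, a new block therefore allows at most $q$ choices, or $d$ choices at the start of a circle. Since $q\ge3$,

$$q^{-n/2}\mathcal N(\mathfrak c)\le2^b\omega(\mathfrak c),\qquad \omega(\mathfrak c)=3^{p-n/2}.\tag{2.7}$$

**Proposition 2.1.** *Let $Z_h(M)$ be the sum of $\omega(\mathfrak c)$ over all $n_1,\dots,n_b$ with $n\le M$ and all configurations with the given $h$. There is a constant $C=C(b)$ such that*

$$Z_h(M)\le C^{h+1}\min\{h+1,M\}^{5h/2}\sum_{e\le3h+b}\binom Me.\tag{2.8}$$

*The part of $Z_h(M)$ that comes from non-generic configurations obeys the same bound with $e\le3h+b-1$.*

*Remark.* The exponent $5/2$ is not optimal. What matters below is that it is less than $3$.

### 2.3 Recurrent relations and estimates

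A *link* is a component of $\mathcal G$ that consists of two simple vertices and contains no root. Each simple block meets at most two links, so the links arrange the simple blocks into paths and cycles. Cycles cannot occur, because a circle running through one would have no root. We call the paths *chains*. A simple block that meets no link is a chain of length one.

The proposition rests on two lemmas.

**Lemma 2.1.** *For every $\varepsilon>0$ there is $C=C(\varepsilon,b)$ such that the number of configurations with given $n_1,\dots,n_b$ and $h$ is at most*

$$C^{h+1}e^{\varepsilon n}n^{5(h+b)/2}.$$

**Lemma 2.2.** *A configuration has at most $3h+b$ chains. Equality holds if and only if it is generic.*

#### 2.3.1 The majorizing recurrence

We prove Lemma 2.1. It is enough to take $\varepsilon\le1$ and obtain the bound with $e^{7\varepsilon n}$.

Put $\gamma'=\gamma t$. Read each cycle of $\gamma'$ from its least element, and list the cycles in the order of these elements. This defines a new order $\prec$ on the strands. Write the pairs of $\pi$ as $t_i=(x_i\ y_i)$, $k<i\le k+n$, with $y_i\prec x_i$ and $y_{k+1}\prec y_{k+2}\prec\cdots$. Thus $y_i$ is the first strand not used by an earlier pair.

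The permutations $\beta_i=\gamma t_1\cdots t_i$ lead from $\gamma$ to $\alpha\theta$. Each step either splits a cycle or merges two cycles. Since $\#\gamma=2b$ and $\#(\alpha\theta)=n+k-2h$, exactly $h+b$ steps are merges.

Call step $i$ *forced* if $i\ge k+2$ and $\gamma'x_i=x_{i-1}$. We claim that a step $i>k$ is forced whenever $y_i$ is not first in its $\gamma'$-cycle, $x_i$ is not last in its $\gamma'$-cycle, and $y_i$ lies in a face of length two. Indeed, put $y'=\gamma'^{-1}y_i$. The last condition gives $\pi y'=\gamma'x_i$, so

$$y'\prec y_i\prec x_i\prec\pi y'.$$

As $y'$ immediately precedes $y_i$, it follows that $y'=y_{i-1}$ and $x_{i-1}=\gamma'x_i$.

We have $\#\gamma'\le2b+k$. By (2.5), the number of steps that are not forced is therefore at most

$$k+2(2b+k)+12h\le18h+4b.$$

A *plan* consists of the number $k$, the sequence $y_1,\dots,y_k$, the set of forced steps and the set of merges. The inequality $\sum_{i\le j}\binom mi\le\varepsilon^{-j}e^{\varepsilon m}$ shows that there are at most $C^{h+1}e^{4\varepsilon n}$ plans.

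Fix a plan. Then $y_i$ is always determined by the earlier steps, and so is $x_i$ when the step is forced. Let $R_i$ be the number of configurations with this plan and with prescribed first $i$ steps. These numbers satisfy

$$R_{i-1}=\sum_{x_i}R_i,\qquad R_{k+n}\le1.\tag{2.9}$$

We majorize (2.9) with the help of

$$\Psi(\beta)=\prod_{c\text{ cycle of }\beta}\psi(|c|),\qquad \psi(\ell)=(1+\varepsilon\ell)^{-3/2}.$$

Note that $e^{-3\varepsilon n}\le\Psi\le1$. For $0<m<\ell$ and $\ell'\le2n$ we have

$$\psi(m)\psi(\ell-m)\le\psi(\ell),\qquad \sum_{m=1}^{\ell-1}\psi(m)\psi(\ell-m)\le C_\varepsilon\psi(\ell),$$

$$\psi(\ell+\ell')\le(1+2n)^{3/2}\psi(\ell)\psi(\ell').$$

The second inequality holds because $\psi$ is summable and $\psi(\ell/2)\le2^{3/2}\psi(\ell)$.

When a cycle of length $\ell$ containing $y_i$ is split, the choices of $x_i$ correspond to the lengths $(m,\ell-m)$. A merge has at most $2n$ choices. Summing over the $x_i$ allowed by the plan, we obtain

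$$\sum_{x_i}\Psi(\beta_i)\le\kappa_i\Psi(\beta_{i-1}),\qquad
\kappa_i=\begin{cases}1&\text{for a forced split},\\ C_\varepsilon&\text{for any other split},\\ 2n(1+2n)^{3/2}&\text{for a merge}.\end{cases}$$

Downward induction in (2.9) now gives

$$R_i\le e^{3\varepsilon n}\kappa_{i+1}\cdots\kappa_{k+n}\Psi(\beta_i).$$

Hence $R_0\le C^{h+1}e^{3\varepsilon n}n^{5(h+b)/2}$. Summing over the plans proves Lemma 2.1.

#### 2.3.2 Estimate for the number of chains

We prove Lemma 2.2. First we check that *the non-simple blocks together contain at most $2k$ vertices of degree two*.

Choose positive strands as in (a). Let $B$ be a block containing $k_B$ of the transpositions, and let $\sigma$ be the restriction of $\theta$ to its positive strands. On the other strands of $B$, the permutation $\theta$ is conjugate to $t\sigma^{-1}$.

If $k_B=0$, then $\sigma$ is a single cycle. Both vertices of $B$ then have degree $|B|$, which equals two only when $B$ is simple.

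Suppose $k_B\ge1$. The permutation $\sigma$ and the transpositions act transitively on the positive strands of $B$. So at least $\#\sigma-1$ of the $k_B$ multiplications leading from $\sigma^{-1}$ to $t\sigma^{-1}$ are merges, and

$$\#\sigma+\#(t\sigma^{-1})\le k_B+2.$$

For $k_B\ge2$ the right-hand side is at most $2k_B$. For $k_B=1$ there are at most three vertices. Three vertices of degree two would give $|B|=3$ with $\sigma$ a product of 2-cycles, which is impossible. The assertion follows.

Let $e$ be the number of chains. Exactly $2e$ simple vertices lie outside the links. For such a vertex $v=(s\ s')$, let $u$ and $u'$ be the vertices containing $\alpha s$ and $\alpha s'$. Both differ from $v$, by (c). We distinguish four types, and let $\nu_1,\dots,\nu_4$ count them.

1. *$u=u'$ is simple.* Then $\{u,v\}$ is a component containing a root. Hence $\nu_1\le2b$.
2. *$u=u'$ is non-simple of degree two.* Then $u$ determines $v$. Hence $\nu_2\le2k$.
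3. *$u=u'$ has degree at least three.*
4. *$u\ne u'$.*

To bound $\nu_3$ and $\nu_4$, give each strand in a face $f$ the charge $(|f|-2)/(2|f|)$. This is $0$ for $|f|=2$, it is $1/6$ for $|f|=3$, and it is at least $1/4$ otherwise. By (2.5), the total charge is $2h-k$. In the face of $s$, the preceding strand is $\theta^{-1}\alpha s\in u$ and the following one is $\alpha s'\in u'$.

For type 4 these two strands differ, so the face of $s$ has length at least three. The same holds for $s'$. Thus $s$ and $s'$ together carry charge at least $1/3$.

For type 3, the faces of $s$ and $s'$ cannot both have length two, since $u$ would then have degree two. Suppose that the face of $s$ is longer. Length three would create a loop at $u$, so its length is at least four. We assign to $v$ the charges of $s$ and $\alpha s'$, which total at least $1/2$. The strand $\alpha s'$ lies at a non-simple vertex and is assigned only to $v$.

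Therefore $\nu_3/2+\nu_4/3\le2h-k$, and

$$2e\le2b+2k+3(2h-k)-\nu_3/2=6h+2b-k-\nu_3/2.\tag{2.10}$$

Suppose that $e=3h+b$. Then $k=\nu_2=\nu_3=0$, and the roots lie in $b$ distinct components of type 1. Moreover, all the charge is carried by vertices of type 4, whose faces have length three. The neighbours of such a vertex share a face with it and so carry charge, which makes them simple.

Consequently no edge joins a simple vertex to a non-simple one. Following each circle from its root, we see that all blocks are simple. The components of $\mathcal G$ are then cycles, each with two faces of its own length. These lengths are two or three, so the configuration is generic.

Conversely, a generic configuration has $2h$ triangles by (2.5), and so $2e=6h+2b$. Lemma 2.2 is proved.

#### 2.3.3 Proof of Proposition 2.1

A chain of length $\ell$ consists of two runs of $\ell$ consecutive sites, matched in the same or in the opposite order. Neither run has a root in its interior. Replace each run by a single site, and do this for every chain. We call the result the *core*.

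This operation removes the links from $\mathcal G$ and otherwise leaves the graph unchanged. It preserves the order of the strands moved by the $t_i$. Each removed link lowers $n$ and the number of faces by two, and $p$ by one. So the core is a configuration with the same $k$, $h$ and $\omega$.

The original configuration is recovered from its core and the lengths of its chains, and every choice of positive lengths occurs. A core with $e$ simple blocks thus comes from at most $\binom Me$ configurations with $n\le M$.

Consider a core with $n'$ sites. It has at most $3h+b$ simple blocks, and at most $k\le2h$ other blocks of size two. Every remaining block $B$ satisfies $1-|B|/2\le-|B|/6$. Hence

$$\omega\le3^{-(n'-10h-2b)/6}.$$

Apply Lemma 2.1 with $\varepsilon=(\log3)/12$. The total weight of the cores with $n'\le M$ is at most

$$C^{h+1}\sum_{n'\le M}3^{-n'/12}(n')^{b+5(h+b)/2}\le C_1^{h+1}\min\{h+1,M\}^{5h/2}.$$

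Together with Lemma 2.2, this proves both assertions of the proposition.

### 2.4 Limits of the moments

For a real even function $\varphi\in C_c^\infty(\mathbb R)$, define the polynomial

$$P_\varphi(x)=\frac1L\sum_{n\in\mathbb Z}\varphi(n/L)\,T_{|n|}(x/2).\tag{2.11}$$

We allow $\varphi$ to depend on $L$. Such a family is called *admissible* if its supports stay bounded and it converges with all derivatives as $L\to\infty$. In limiting expressions, $\varphi$ denotes the limit function.

We compare $H_N$ with a GOE matrix $W$ of size $K$, normalized as in subsection 4.2. For $W$ we take $L=K^{1/3}$.

**Proposition 2.2.** *Let $\varphi_1,\dots,\varphi_b$ be admissible and let $\varsigma_j=\pm1$. The following limits exist, depend only on the limit functions, and satisfy*

$$\lim_{N\to\infty}\mathbf E\prod_{j=1}^b\operatorname{Tr}P_{\varphi_j}(\varsigma_jH_N)=\prod_{\varsigma=\pm1}\ \lim_{K\to\infty}\mathbf E\prod_{j:\,\varsigma_j=\varsigma}\operatorname{Tr}P_{\varphi_j}(W).\tag{2.12}$$

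*Proof.* By (1.3),

$$\operatorname{Tr}P_\varphi(\varsigma H_N)=\frac DL(q-1)\sum_{m\ge1}q^{-m}\big(\varphi(0)-\varphi(2m/L)\big)+\frac1L\sum_{n\ge1}\varsigma^n\varphi(n/L)X_n.\tag{2.13}$$

We have $(q-1)\sum m^2q^{-m}=A$, and $(q-1)\sum m^4q^{-m}$ is bounded for $q\ge3$. By Taylor's formula, the first term of (2.13) tends to $-2\varphi''(0)$.

For $W$, the same identity holds with the variables $X_n^W$ of (4.3), and with first term $L^2(\varphi(0)-\varphi(2/L))$. This also tends to $-2\varphi''(0)$. It therefore suffices to prove (2.12) with each trace replaced by the last sum in (2.13).

By (2.6) and (4.4), the joint moment of these sums has, in both ensembles, the form

$$\sum_{n_1,\dots,n_b}\ \sum_{\mathfrak c}L^{-3h-b}\mu(\mathfrak c)\prod_j\varsigma_j^{n_j}\varphi_j(n_j/L).\tag{2.14}$$

For $H_N$ we have $\mu=(-1)^kA^hq^{-n/2}\mathcal N$. For $W$ we have $\mu=1$ when all blocks are simple, and $\mu=0$ otherwise. In both cases $|\mu|\le2^b3^h\omega$. Only lengths $n\le M=O(L)$ occur, so (2.6) applies for large $N$.

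*Domination.* If $3h+b\le M$, the last sum in (2.8) is at most $(3M/(3h+b))^{3h+b}$. The terms of (2.14) with this value of $h$ then total at most

$$C^{h+1}(h+1)^{-h/2}$$

in absolute value. If $3h+b>M$, the last sum in (2.8) is at most $2^{3h+b}$, and these terms total at most $C^{h+1}L^{-h/2}$. Thus (2.14) is dominated by a convergent series in $h$, uniformly for large $L$.

We may now fix $h$. By Proposition 2.1, the non-generic configurations contribute $O(1/L)$. There are finitely many generic cores, each with $e=3h+b$ chains. Fix one, and let $\ell_1,\dots,\ell_e$ be the chain lengths.

*The generic weights.* A compatible labelling assigns a letter to each vertex of $\mathcal G$, with inverse letters at the two vertices of a block. The words are cyclically reduced exactly when adjacent vertices carry different letters.

Each of the $2h$ triangles has $dq(d-2)$ labellings, and each of the $b$ root components has $dq$. Once these are chosen, each chain must be filled by a reduced word with prescribed first and last letters. By (4.6), a chain of length $\ell\ge2$ has

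$$\frac{q^\ell}{dq}\big(1+O(3^{-\ell})\big)$$

fillings. Since $\sum\ell_i=n/2$, we obtain

$$q^{-n/2}\mathcal N=\frac{(dq(d-2))^{2h}(dq)^b}{(dq)^{3h+b}}\big(1+O(3^{-\min\ell_i})\big)=A^{-h}\big(1+O(3^{-\min\ell_i})\big).$$

When some $\ell_i=1$, this follows directly from (2.7). Hence $\mu=1+O(3^{-\min\ell_i})$, and the error contributes $O(1/L)$ to (2.14).

*The limit.* Let $m_{ji}$ be the number of sites of the $i$-th block of the core that lie on circle $j$. Then $n_j=\sum_im_{ji}\ell_i$ and $\sum_jm_{ji}=2$. In both ensembles, the remaining contribution of the core is

$$L^{-e}\sum_{\ell_1,\dots,\ell_e\ge1}\ \prod_j\varsigma_j^{n_j}\varphi_j(n_j/L).$$

If a chain joins two circles of opposite signs, this sum alternates in the length of that chain and tends to zero. Otherwise the product of the signs is one, and the sum tends to

$$\int_{\mathbb R_+^e}\prod_j\varphi_j\Big(\sum_im_{ji}u_i\Big)\,du.$$

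A core of the latter kind is a pair of generic cores, one on the circles with $\varsigma_j=1$ and one on the others. The integral factorizes accordingly, and (2.12) follows. $\square$

We record two ways to form admissible families. From

$$P_\varphi(2\cos\vartheta)=L^{-1}\sum_n\varphi(n/L)e^{in\vartheta}$$

we see that $P_\varphi(x)^2$ and $L^2(x-2)P_\varphi(x)$ are again of the form (2.11). The corresponding functions are

$$\frac1L\sum_m\varphi(m/L)\varphi(u-m/L),\qquad L^2\big(\varphi(u+1/L)+\varphi(u-1/L)-2\varphi(u)\big).\tag{2.15}$$

Both are admissible.

### 2.5 Proof of Theorem 2.1

Take $\varphi\ge0$ with $\varphi\ge1$ on $[1,2]$. By Proposition 2.2 and (2.15), the expectations $\mathbf E\operatorname{Tr}P_\varphi(\pm H_N)^2$ converge along every sequence $r(N)$ to the same finite limit. They are therefore bounded uniformly in $r$ for all $N\ge N_0$.

Write $2+sN^{-4/3}=2\cosh u$ with $u\ge0$. For $s\le N^{4/3}$ we have $Lu\ge\sqrt s/2$. Hence, for every $x\ge2\cosh u$,

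$$P_\varphi(x)\ge\frac1L\sum_{L\le|n|\le2L}\cosh(nu)\ge c\,e^{\sqrt s/2}.$$

Markov's inequality gives (2.1) for $N\ge N_0$. For $N<N_0$ the range of $s$ is bounded, and it is enough to increase $C$.

### 2.6 Proof of Theorem 2.2

Let $\xi_N^\pm$ be the point process formed by the numbers $L^2(\pm\lambda_i-2)$, $1\le i\le D$. We write $\xi(g)$ for the sum of $g$ over the points of $\xi$, and $\|\cdot\|_m$ for the $L^m$ norm of a random variable.

For a fixed real even $\varphi\in C_c^\infty(\mathbb R)$, put

$$f_\varphi(a)=\int\varphi(u)\cos(u\sqrt{-a})\,du,\qquad p_N(a)=P_\varphi(2+a/L^2).$$

Then $p_N\to f_\varphi$ locally uniformly. By Proposition 2.2 and (2.15), the variables $\xi_N^\pm(p_N^2)$ and $\xi_N^\pm(a^2p_N^2)$ are bounded in every $L^m$.

*Subsequential limits.* Given a compact interval, choose $\varphi\ge0$ with small support so that $f_\varphi>1$ on that interval. This shows that the number of points in the interval is bounded in every $L^m$. In particular, the pairs $(\xi_N^+,\xi_N^-)$ are tight in the vague topology. Let $(\xi^+,\xi^-)$ be a subsequential limit.

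The points with $|a|>R$ contribute $O(R^{-2})$ to $\xi_N^\pm(p_N^2)$ in every $L^m$. Insert a continuous cutoff, let $N\to\infty$, and then let $R\to\infty$. We find that the joint moments of the variables $\xi_N^\pm(p_N^2)$ converge to those of $\xi^\pm(f_\varphi^2)$.

The same argument applies to the upper edge of $W$, where the limit is the Airy$_1$ process. Let $\eta^+$ and $\eta^-$ be independent copies of that process. Proposition 2.2 gives

$$\mathbf E\prod_j\xi^{\varsigma_j}(f_{\varphi_j}^2)=\mathbf E\prod_j\eta^{\varsigma_j}(f_{\varphi_j}^2)\tag{2.16}$$

for all choices of the functions and signs.

*Identification of the limit.* Fix $s>0$ and let $\varphi$ be the centered Gaussian density of variance $2s$. Its transform is $f(a)=e^{sa}$. Take an even smooth cutoff $0\le\chi\le1$ of compact support, equal to one near the origin. Let $f_R$ be the transform of $\varphi(u)\chi(u/R)$.

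Then $f_R\to f$ pointwise. For $a\ge0$ we have $0\le f_R(a)\le e^{sa}$. As $a\to-\infty$, the functions $f_R$ decay faster than any power, uniformly in $R\ge1$. By subsection 4.4 and dominated convergence,

$$\|\eta^\pm((f_R-f)^2)\|_m\longrightarrow0.$$

The difference $f_R-f_{R'}$ is the transform of a compactly supported function. So Fatou's lemma and (2.16) give, for every integer $m\ge1$,

$$\|\xi^\pm((f_R-f)^2)\|_m\le\liminf_{R'\to\infty}\|\eta^\pm((f_R-f_{R'})^2)\|_m=\|\eta^\pm((f_R-f)^2)\|_m.$$

By the Cauchy–Schwarz inequality, $\xi^\pm(f_R^2)\to\xi^\pm(f^2)$ in every $L^m$, and likewise for $\eta^\pm$. Thus (2.16) extends to the functions $e^{2s_ja}$ with arbitrary $s_j>0$.

The joint moment measures of $(\xi^+,\xi^-)$ and $(\eta^+,\eta^-)$ therefore have the same finite Laplace transforms, and so they coincide. These measures determine the law of $(\eta^+,\eta^-)$, by subsection 4.4. Hence $(\xi_N^+,\xi_N^-)$ converges in law to $(\eta^+,\eta^-)$.

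Theorem 2.1 shows that no point escapes to $+\infty$, so the top $m$ points also converge. Since $F_1$ is continuous, (2.3) follows. Theorem 2.2 is proved.

## 3 Tensor product ensemble

Let $U_1,\dots,U_r,V_1,\dots,V_r$ be independent Haar unitary matrices of size $N$, and put

$$\widetilde H_N=q^{-1/2}\sum_{i=1}^r\left(U_i\otimes V_i+U_i^*\otimes V_i^*\right).$$

This matrix has size $D=N^2$ and no trivial eigenvalue.

**Theorem 3.1.** *The estimate (2.1) holds for $\widetilde H_N$. So does the convergence in Theorem 2.2, with the same $L$ and with the Airy$_2$ process in place of Airy$_1$. In particular,*

$$\mathbf P\{\|\widetilde H_N\|\le2\}\longrightarrow F_2(0)^2,$$

*where $F_2$ is the GUE Tracy–Widom distribution function.*

### 3.1 Proof of Theorem 3.1

We may replace each $V_i$ by its complex conjugate. Then (1.3) holds for $\widetilde H_N$, with

$$X_n=q^{-n/2}\sum_w\operatorname{Tr}w(U)\,\operatorname{Tr}w^{-1}(V).$$

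The strands $(j,i,+)$ now carry entries of the matrices $U$, and the strands $(j,i,-)$ carry entries of the matrices $V$. In the derivation of (4.2), the involution $\pi$ and the transpositions $t_i$ must therefore preserve the last coordinate. No site can be isolated. Thus (2.6) holds with the sum restricted to the configurations that preserve this coordinate.

This class is stable under passing to the core and under changing the chain lengths. Proposition 2.1 still bounds its total weight, and the count of generic labellings is unchanged. By subsection 4.2, the members of this class with only simple blocks are exactly the terms of the expansion for GUE.

Proposition 2.2 therefore holds with GUE in place of GOE. Subsections 2.5 and 2.6 then apply without change.

## 4 Auxiliary relations

### 4.1 Integration by parts on the unitary group

For $m\le N$, the Weingarten formula [7] reads

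$$\mathbf E\prod_{a=1}^mU_{i_aj_a}\overline{U_{i'_aj'_a}}=\sum_{\sigma,\tau\in S_m}\operatorname{Wg}(\tau^{-1}\sigma)\prod_a\delta_{i_a,i'_{\sigma a}}\delta_{j_a,j'_{\tau a}}.$$

In the group algebra of $S_m$ one has [6, 16]

$$\sum_t\operatorname{Wg}(t)\,t=\prod_{y=1}^m(N+J_y)^{-1},\qquad J_y=\sum_{x<y}(x\ y).\tag{4.1}$$

This is the solved form of the recurrence obtained by integrating by parts in one entry at a time. Expanding (4.1) gives an absolutely convergent sum over the sequences (2.4), each with weight $(-1)^kN^{-m-k}$.

Give each strand $s$ an index $i_s$, so that it carries the entry $w(s)_{i_s,i_{\gamma s}}$. Call the strand positive if its letter is a generator. Apply the Weingarten formula to each generator separately. Then $\sigma$ and $\tau$ become bijections from the positive strands to the others.

Extend $\sigma$ to an involution $\pi$, and put $t=\tau^{-1}\sigma$. The Kronecker symbols say precisely that the indices are constant on the cycles of $\gamma t\pi$. Hence, for arbitrary words of total length $n\le N$,

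$$\mathbf E\prod_j|\operatorname{Tr}w_j(U)|^2=\sum(-1)^kN^{\#(\gamma t\pi)-n-k},\tag{4.2}$$

where the sum runs over all $(\pi;t_1,\dots,t_k)$ compatible with the words.

We now center the traces. Let $\operatorname{Ad}V(X)=VXV^*$, and let $\Pi$ be the orthogonal projection onto the scalar matrices. Then $\Pi\operatorname{Ad}V=\operatorname{Ad}V\,\Pi=\Pi$. If $w(U)$ is the product of the letters $V_1,\dots,V_m$, it follows that

$$|\operatorname{Tr}w(U)|^2-1=\operatorname{Tr}\prod_{a=1}^m(\operatorname{Ad}V_a-\Pi).$$

Expand these products. We have $\Pi=\mathbf E\operatorname{Ad}V$ for a Haar matrix $V$. So placing $\Pi$ at a set $I$ of sites amounts to giving each of those sites a new independent generator. By (4.2), the expectation is then the sum of those terms for the original words in which every site of $I$ is isolated. Summing over $I$ with the sign $(-1)^{|I|}$ leaves exactly the terms with no isolated site.

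Finally, $w(\theta s)=w(s)$, whereas $w(\alpha s)\ne w(s)$ for cyclically reduced words. Condition (c) thus holds automatically. Summing over the words gives (2.6).

### 4.2 Gaussian ensembles

We normalize the GOE by

$$\mathbf E\,W_{ij}W_{kl}=K^{-1}(\delta_{il}\delta_{jk}+\delta_{ik}\delta_{jl}).$$

For the GUE only the first term is present. Put

$$X_n^W=2\operatorname{Tr}T_n(W/2)+K\mathbf 1_{\{n=2\}}.\tag{4.3}$$

Then

$$\mathbf E\prod_jX_{n_j}^W=\sum_{\mathfrak c:\ \text{all blocks simple}}K^{-h}.\tag{4.4}$$

This is the familiar cancellation produced by Chebyshev polynomials (compare [14]). We include its proof.

Wick's formula for $\mathbf E\prod_j\operatorname{Tr}W^{n_j}$ pairs the sites and chooses one of the two covariance terms for each pair. The two choices correspond to the two simple blocks on that pair. The first term corresponds to the block in which $\pi$ preserves the last coordinate.

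The summation indices sit on the edges of $\mathcal G$ and are constant on each component. Without loops, there are $\#(\alpha\theta)/2$ components. Such a pairing thus has weight $K^{\#(\alpha\theta)/2-n/2}=K^{-h}$.

A loop arises exactly when two consecutive factors are contracted by the first covariance term. This contraction replaces $W^2$ by the identity. On a circle of length $n\ne2$, distinct loops use disjoint pairs of sites. There are $\frac n{n-m}\binom{n-m}m$ ways to choose $m$ disjoint consecutive pairs, and

$$\sum_m(-1)^m\frac n{n-m}\binom{n-m}m x^{n-2m}=2T_n(x/2).$$

Inclusion and exclusion over the loops therefore replaces $\operatorname{Tr}W^n$ by $X_n^W$. For $n=2$, the two loops occur together. The result is then $\operatorname{Tr}W^2-2K+K$, which again equals $X_2^W$. This proves (4.4).

### 4.3 Reduced words and related identities

Let $\rho$ be a $D$-dimensional unitary representation of the free group on $r$ generators. Put $H=q^{-1/2}\sum_x\rho(x)$, where $x$ runs over the $d$ letters. Let $B$ be the block matrix with entries $B_{xy}=\mathbf 1_{\{y\ne x^{-1}\}}\rho(y)$. The Ihara–Bass formula [10] states that

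$$\det(1-zB)=(1-z^2)^{(r-1)D}\det(1-z\sqrt q\,H+qz^2).\tag{4.5}$$

The trace of $B^n$ is the sum of $\operatorname{Tr}\rho(w)$ over the cyclically reduced words of length $n$. Taking logarithms in (4.5) and comparing coefficients gives (1.3).

The scalar matrix $(\mathbf 1_{\{y\ne x^{-1}\}})$ has eigenvalue $q$ on the constant vectors and norm one on their orthogonal complement. Hence the number of reduced words of length $\ell$ with prescribed first and last letters is

$$q^{\ell-1}/d+\delta,\qquad|\delta|\le1.\tag{4.6}$$

### 4.4 The Airy processes

We use the following classical facts [1, 8, 18, 19]. The rescaled top eigenvalues $K^{2/3}(\lambda_i(W)-2)$ converge to the Airy$_1$ process for GOE, and to the Airy$_2$ process for GUE. The first process is Pfaffian and the second is determinantal. In both cases the kernel is locally bounded and grows at most polynomially. The largest point has a continuous law, and exceeds $a>0$ with probability at most $C\exp(-ca^{3/2})$.

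Two consequences are needed. First, Hadamard's inequality bounds the $m$-th factorial moment of the number of points in a compact set by $C^mm^{m/2}$. These counts therefore have exponential moments. So the moment measures determine the law of the process, and also that of a pair of independent copies.

Second, the $L^m$ norm of the number of points in $[a,a+1]$ grows at most polynomially in $|a|$. By the tail bound and the Cauchy–Schwarz inequality, it decays faster than any exponential as $a\to+\infty$. Hence $\eta(g)$ has all moments whenever $g$ is locally bounded, decays faster than any power at $-\infty$, and grows at most exponentially at $+\infty$.
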